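\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\def\N{{\mathbb N}}\def\Z{{\mathbb Z}}\def\R{{\mathbb R}}\def\C{{\mathbb C}}
\def\eps{\varepsilon}
\def\LL{{\cal L}}\def\YY{{\cal Y}}\def\BB{{\cal B}}\def\VV{{\cal V}}\def\NN{{\cal N}}
\def\mm{{\mathfrak m}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\newtheorem{Lemma}{Lemma}
\newtheorem{Corollary}{Corollary}
\newtheorem{Theorem}{Theorem}
\newtheorem{Definition}{Definition}

\begin{document}
\title{Mixed counting functions in thin shells and application to lattice points with prime coordinates}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf\large Abstract:}
{\it Let $F$ be the gauge of a convex body in $\R^n$, $n\ge200$, whose boundary is $C^3$ with nonzero curvature. We prove unconditionally that the shell $t<F(m)\le t+h$ contains the expected number of points with prime coordinates as soon as $h\ge t^{-1+\eps}$. The exponent $-1$ is best possible. No algebraic or additive structure of $F$ is assumed. The same result holds for nonconvex curved hypersurfaces and for a class of weights $f_1(m_1)\cdots f_n(m_n)$ which includes the M\"obius function and the $k$-free integers.}

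\medskip
\noindent{\bf Mathematics Subject Classifications: 11P21, 11P32, 11P55, 11D75, 11N37.}\\
{\bf Key words: lattice points, primes, thin shells, curvature, almost orthogonality, representation of integers.}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}
Let $f:\N^n\to\C$ be an arithmetic function, and let $F$ be positive and homogeneous of degree $1$ on a cone $\Omega\subset\R_+^n$. The mixed counting function of these data is
$$N(f;F;t)=\sum_{m\in\N^n\cap\Omega,\ F(m)\le t}f(m).$$
Essouabri \cite{E} studied it for $F=P^{1/d}$, with $P$ a form of degree $d$, through the first pole of $\sum f(m)P(m)^{-s/d}$. For elliptic $P$ he obtained formulas $N(f;F;t)=Ct^n+O(t^{n-\theta})$ for points with $k$-free coordinates and, under the Riemann hypothesis, for $f(m)=\Lambda(m_1)\cdots\Lambda(m_n)$. The last formula is a long average of the number of representations of an integer as $P(p_1,\dots,p_n)$. To learn which numbers are represented, or nearly represented, one has to shorten the average. The question is then:

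\begin{quote}
How small can $h$ be if $N(f;F;t+h)-N(f;F;t)$ is to have its expected size?
\end{quote}

There is an obvious limit. For $F(m)=K|m|$ the values of $F^2$ are multiples of $K^2$, so there are empty shells of width $\asymp K^2/t$. Subtracting two asymptotic formulas stays far from this limit, because the zeros of $\zeta$ contribute terms of size $t^{n-1/2}$ to $N(f;F;t)$; see \cite{HR} for $n=2$.

For special $F$ much is known. The circle method handles primes on diagonal hypersurfaces (Hua \cite{H}, Piatetski-Shapiro \cite{PS}), on integral quadrics (Zhao \cite{Z}, Green \cite{Gr}, Pei \cite{P}), and on the level sets of integral forms whose number of variables is large in terms of the degree (Cook and Magyar \cite{CM}; see \cite{DY} for a recent bound, exponential in the degree). Where they apply, these results are more precise than ours. For $f=1$ and an arbitrary ellipsoid the limit $1/t$ was reached by Bentkus and G\"otze \cite{BG,Go}. For a general smooth convex body and $f=1$, Guo's remainder estimate \cite{Gu} allows $h\ge t^{-1+\beta+\eps}$ with $\beta=(n^2+3n+8)/(n^3+n^2+5n+4)$. For primes and a general convex body we know of no earlier result with $h\le1$.

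In this article we reach the optimal exponent for every curved $F$ in dimension $n\ge200$. The main result is Theorem \ref{T1} (\S3.2). Here is a special case. Let ${\cal K}\subset\R^n$ be a convex body with $0$ in its interior, whose boundary is $C^3$ with nonzero Gaussian curvature, and let $F$ be its gauge. Then
$$\#\{(p_1,\dots,p_n):\ t<F(p)\le t+h\}\sim\vol({\cal K}\cap\R_+^n)\,\frac{(t+h)^n-t^n}{(\log t)^n}\qquad(t^{-1+\eps}\le h\le t).$$

The proof works in cubes of side about $t^{1/3}$, where $F^2$ is essentially a quadratic polynomial with real coefficients. It has three parts.
\begin{enumerate}
\item We cut each cube into thin slices parallel to the tangent plane. For most cubes, an iteration over scales gives a sharp mean value bound for quadratic exponential sums on a slice (Lemmas \ref{Lbias} and \ref{Lmean}).
\item A number $\kappa$ measures how far the hypersurface is from having a separated equation $\sum\psi_i(y_i)=0$. The Cotlar--Stein lemma removes all frequencies which are large in terms of $\kappa$, for arbitrary bounded product weights (Lemma \ref{Lbil}).
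\item At the remaining frequencies the variables separate (Lemma \ref{Lloc}). Only here is arithmetic used, through the theorem of Matom\"aki, Radziwi{\l}{\l}, Shao, Tao and Ter\"av\"ainen \cite{M} on almost all intervals of length $X^{1/3+\eps}$.
\end{enumerate}
Several ideas are borrowed. Lemma \ref{Lb}(a) is a form of Davenport's shrinking lemma \cite{D}. Lemma \ref{Lb}(b) and its use in Lemma \ref{Lmean} follow the multiplicative inequality of \cite{BG}. Case distinctions according to the off-diagonal part of a form occur in \cite{CM,Z}, and operators with quadratic phases are used in \cite{Gr}.

\section{Preliminaries}
\subsection{Notations}
\begin{enumerate}
\item Throughout, $n\ge200$ and $t$ is large. Implied constants may depend on $n,F,\Omega$, on the functions $f_i$, and on the fixed parameters $\eps,\eta,A,A'$.
\item We write $e(x)=e^{2\pi ix}$, $|x|$ for the Euclidean norm and $Q[y]=y\cdot Qy$. The symbol $\|\cdot\|$ is the operator norm for matrices and the distance to $\Z$ for real numbers.
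\item A {\it block} is a subset $J\subset\{1,\dots,n\}$ with exactly $40$ elements. Subvectors and submatrices are written $x_J$ and $Q_{J'J}$.
\item $\omega_H(u)=H^{-1}(1+|u|/H)^{-2}$.
\end{enumerate}

\subsection{Preliminaries from the geometry of numbers}
Let ${\cal C}\subset\R^d$ be a symmetric convex body and $r\ge1$. Covering by translates of ${\cal C}/2$ and taking differences gives
\begin{equation}\label{cover}
\#\big(\Z^d\cap(x+r{\cal C})\big)\ll r^d\,\#(\Z^d\cap{\cal C})\qquad(x\in\R^d).
\end{equation}
For a centred ellipsoid $\Gamma$ with norm $\|\cdot\|_\Gamma$ and polar $\Gamma^\circ$, put $\gamma_\Gamma(u)=\exp(-\pi\|u\|_\Gamma^2)$ and $|\Gamma|=\int\gamma_\Gamma\asymp\vol\Gamma$. Poisson summation gives
\begin{equation}\label{poisson}
\Big|\sum_{u\in\Z^d}\gamma_\Gamma(u+x)e(\xi\cdot u)\Big|\le|\Gamma|\sum_{w\in\Z^d}\gamma_{\Gamma^\circ}(\xi-w).
\end{equation}
For $x=0$ the sum on the left equals the right side.

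Call $\Gamma$ {\it thick} if $\Gamma^\circ\cap\Z^d=\{0\}$. In that case (\ref{cover}) and (\ref{poisson}) give $\#(\Z^d\cap\Gamma)\asymp\sum_u\gamma_\Gamma(u)\asymp|\Gamma|$. It follows, by covering, that a convex body ${\cal C}$ which contains a thick ellipsoid has $O(\vol{\cal C})$ lattice points.

For a real $d\times d$ matrix $B$ and two ellipsoids, define
$$b(B;\Gamma,\Gamma')=\frac1{|\Gamma||\Gamma'|}\sum_{u,v}\gamma_\Gamma(u)\gamma_{\Gamma'}(v)e(v\cdot Bu)=\frac1{|\Gamma|}\sum_{u,w}\gamma_\Gamma(u)\gamma_{\Gamma'^\circ}(Bu-w).$$
Applying (\ref{cover}) in $\R^{2d}$ we get
\begin{equation}\label{count}
b(B;\Gamma,\Gamma')\asymp|\Gamma|^{-1}\#\{(u,w)\in\Z^{2d}:\ u\in\Gamma,\ Bu-w\in\Gamma'^\circ\}.
\end{equation}
For the same reason, raising the Gaussians in the last sum defining $b$ to fixed positive powers changes it by a bounded factor only.

\begin{Lemma}\label{Lb}
(a) We have $b(B;\Gamma,\Gamma')=b(B^T;\Gamma',\Gamma)$. This number does not decrease when $\Gamma$ or $\Gamma'$ is replaced by a smaller ellipsoid.

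(b) If $\Gamma,\Gamma'$ are thick and $b(B)=b(B;\Gamma,\Gamma')$, then $b(B)\ll1$ and $b(B)b(B')\ll b(B-B')$.
\end{Lemma}
\begin{proof}
The first formula for $b$ gives the symmetry, and the bound $b\ll1$ in the thick case. The second gives monotonicity in $\Gamma'$, hence also in $\Gamma$.

Let ${\cal A},{\cal A}'$ be the sets counted in (\ref{count}) for $B,B'$. For $(u,w)\in{\cal A}$ and $(u',w')\in{\cal A}'$ the difference $u-u'$ takes $O(|\Gamma|)$ values. So one value $u_0$ is taken by $\gg\#{\cal A}\,\#{\cal A}'/|\Gamma|$ quadruples. For these,
$$u\in\Gamma,\qquad(B-B')u-(w-w')\in-B'u_0+2\Gamma'^\circ.$$
Since $\Gamma'$ is thick, $u$ determines $w,w'$ up to $O(1)$ choices. By (\ref{cover}) and (\ref{count}) there are therefore $\ll|\Gamma|\,b(B-B')$ such quadruples.
\end{proof}

\subsection{Curved functions}
\begin{Definition}
Let $\Omega\subset\R_+^n$ be a closed convex cone with nonempty interior. Let $F$ be positive, homogeneous of degree $1$ and $C^3$ on an open cone containing $\Omega\setminus\{0\}$, and put $G=F^2/2$. We say that $F$ is curved on $\Omega$ if $\det G''\ne0$ on $\Omega\setminus\{0\}$. We set $\VV=\vol\{x\in\Omega:F(x)\le1\}$.
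\end{Definition}
Since $G''(x)x=\nabla G(x)$, the condition says that $\{F=1\}$ has nonzero Gaussian curvature in $\Omega$.

Fix a closed cone $\Omega_1$ whose interior contains $\Omega\setminus\{0\}$ and on which $G''$ is still defined and nonsingular away from $0$. Put $\Sigma=\Omega_1\cap\{F=1\}$, and for $z\in\Sigma$ write
$$\nu=\nabla G(z),\qquad Q=G''(z).$$
Let $\sigma$ be surface measure on $\Sigma$ divided by $|\nu|$. For $x=\rho z$ we have $dx=\rho^{n-1}d\rho\,d\sigma(z)$, so $\sigma(\Sigma\cap\Omega)=n\VV$.

Let $\pi_J$ be the orthogonal projection of $\R^J$ onto $\nu_J^\perp$. A block $J$ is {\it rich} at $z$ if $\pi_JQ_{JJ}\pi_J$ has at least $35$ singular values $\ge c_0$. The constant $c_0$ is fixed by the next lemma.

\begin{Lemma}\label{Lrich}
If $c_0>0$ is small enough, then for every $z\in\Sigma$ and all distinct indices $i,j,k,l$ there are three disjoint rich blocks $J_1\supset\{i,j\}$, $J_2\supset\{k,l\}$ and $J_3$.
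\end{Lemma}
\begin{proof}
A nonzero symmetric matrix has a nonsingular principal submatrix of order $1$ or $2$. Taking Schur complements repeatedly, we see that a symmetric matrix of rank $\ge37$ has one of order $37$ or $38$. Deleting at most $80$ indices leaves $Q$ with rank $\ge n-160\ge37$. So we can choose successively three such submatrices, on disjoint index sets avoiding $i,j,k,l$. By continuity and compactness they can be chosen with all singular values $\ge c_0$. Enlarge the index sets to disjoint blocks containing the required indices. Finally, $Q_{JJ}-\pi_JQ_{JJ}\pi_J$ has rank at most $2$.
\end{proof}

\subsection{Results used without proof}
{\bf (A) Fej\'er's kernel.} Let $\psi_x$ be real numbers and $S(\beta)=\sum_xa_xe(\beta\psi_x)$, with $\sum|a_x|<\infty$. If $a_x\ge0$, the sum of the $a_x$ with $\psi_x$ in a given interval of length $H$ is $\ll H\int_{|\beta|\le1/H}|S|$. If $|a_x|\le1$, then $\int_{|\beta|\le1/H}|S|^2\ll H^{-1}\#\{(x,x'):|\psi_x-\psi_{x'}|\le H\}$.

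\smallskip\noindent
{\bf (B) Weyl's inequality} (see \cite[\S4]{GT}). If $|\sum_{1\le j\le L}e(\theta_1j+\theta_2j^2)|\ge\delta L$, there is a positive integer $q\ll\delta^{-O(1)}$ with $\|q\theta_i\|\ll\delta^{-O(1)}L^{-i}$ for $i=1,2$.

\smallskip\noindent
{\bf (C) The Cotlar--Stein lemma} (integral form, \cite{CV}). Let $E_\alpha$ be a continuous, compactly supported family of operators between Hilbert spaces. Suppose that $\int\|E_\alpha E_{\alpha'}^*\|^{1/2}d\alpha'\le M$ and $\int\|E_\alpha^*E_{\alpha'}\|^{1/2}d\alpha'\le M$ for all $\alpha$. Then $\|\int E_\alpha\,d\alpha\|\le M$.

\smallskip\noindent
{\bf (D) Uniformity in almost all intervals} (\cite[Theorem 1.1(i),(ii)]{M}). Let $\Pi$ be the product of the primes below $\exp((\log X)^{1/10})$, and put $\Lambda_X(m)=\frac{\Pi}{\varphi(\Pi)}1_{(m,\Pi)=1}$. Let $g=\mu$ or $g=\Lambda-\Lambda_X$. Fix $A,\eta>0$ and let $X^{1/3+\eta}\le L\le X^{1/2}$. Then for all $x\in[X,2X]$ outside a set of measure $O(X\log^{-A}X)$,
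\begin{equation}\label{unif}
\sup_{I,\psi}\Big|\sum_{m\in I}g(m)e(\psi(m))\Big|\ll L\log^{-A}X.
\end{equation}
Here $I$ runs over the subintervals of $(x,x+L]$ and $\psi$ over the real polynomials of degree $\le2$.

\section{Statements of Main Results}
\subsection{Regular functions: Definition and examples}
\begin{Definition}\label{Dreg}
A function $g:\N\to\C$ with $g(m)\ll(\log2m)^{O(1)}$ is regular, with mean $\mm(g)$, if for each large $X$ there is a function $g^\sharp$ with the following properties.

(i) For some $D=X^{o(1)}$, $g^\sharp$ is a sum of at most $D$ periodic functions, each with period and supremum at most $D$.

(ii) The mean value of $g^\sharp$ is $\mm(g)+O(\log^{-A}X)$ for every $A$.

(iii) The conclusion of (D) holds for $g-g^\sharp$.
\end{Definition}

\noindent{\bf Examples} (verified in \S4.3):
\begin{enumerate}
\item every periodic function, in particular $1$;
\item the M\"obius function, with $g^\sharp=0$;
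\item $\Lambda$ and its restriction $\vartheta$ to the primes, with mean $1$;
\item the indicator of the $k$-free integers, $k\ge2$, with mean $1/\zeta(k)$.
\end{enumerate}

\subsection{Results about thin shells}
Let $n\ge200$, let $F$ be curved on $\Omega$, and let $f(m)=f_1(m_1)\cdots f_n(m_n)$.

\begin{Theorem}\label{T1}
Assume that $f_1,\dots,f_n$ are regular, and put $\mm=\prod_i\mm(f_i)$. For all $\eps,A>0$ we have, uniformly for $t^{-1+\eps}\le h\le t$,
$$N(f;F;t+h)-N(f;F;t)=\mm\,\VV\,\big((t+h)^n-t^n\big)+O\Big(\frac{ht^{n-1}}{(\log t)^A}\Big).$$
\end{Theorem}

A single oscillating factor is enough to force cancellation.

\begin{Theorem}\label{T2}
Assume that $f_1$ is regular with $f_1^\sharp=0$, for example $f_1=\mu$. Let $f_2,\dots,f_n$ be arbitrary functions with $f_i(m)\ll(\log2m)^{O(1)}$. Then, in the same range of $h$,
$$N(f;F;t+h)-N(f;F;t)\ll ht^{n-1}(\log t)^{-A}.$$
\end{Theorem}

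\noindent{\bf Remark 1.} The example $F=K|m|$ shows that the range in Theorem \ref{T1} cannot be extended to $h\ge C/t$, whatever the constant $C$. We do not prove that $t^\eps$ can be replaced by an arbitrary function tending to infinity.

\noindent{\bf Remark 2.} The bound on $n$ depends neither on $\eps$ nor on $F$. We have not tried to minimize it.

\subsection{Lattice points problems and representation of integers}
\begin{Corollary}\label{C1}
Let $n\ge200$, let $F$ be curved on $\Omega$, and let $t^{-1+\eps}\le h\le t$. Put $M=\VV\,((t+h)^n-t^n)$. Among the points $m\in\N^n\cap\Omega$ with $t<F(m)\le t+h$, there are $(1+o(1))M/(\log t)^n$ with all coordinates prime, and $(1+o(1))M/\zeta(k)^n$ with all coordinates $k$-free.
\end{Corollary}

In the next statement the number of variables does not grow with the degree.

\begin{Corollary}\label{C2}
Let $P$ be a real form of degree $d\ge2$ in $n\ge200$ variables. Assume that $\det P''\not\equiv0$ and that $P$ takes a positive value on $\R_+^n$. For every $\eps>0$ and every large real $N$ there are primes $p_1,\dots,p_n$ with
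$$N<P(p_1,\dots,p_n)\le N+N^{1-2/d+\eps}.$$
\end{Corollary}

We also obtain a nondiagonal theorem of Piatetski-Shapiro type. It fails at $c=2$, as $F=2|m|$ shows.

\begin{Corollary}\label{C3}
Let $n\ge200$, let $F$ be curved on $\Omega$, and let $0<c<2$. Every large integer has the form $\lfloor F(p_1,\dots,p_n)^c\rfloor$ with $p_1,\dots,p_n$ prime.
\end{Corollary}

\section{Proofs of Theorems 1 and 2 and their corollaries}
Fix $0<\eta\le1/100$. For $z\in\Sigma$ put
$$\ell=t^{1/3+\eta},\quad\BB=(-\ell,\ell]^n,\quad\YY=\BB\cap(\Z^n-tz),\quad\Psi(y)=t\,\nu\cdot y+\tfrac12Q[y].$$
By Taylor's formula and homogeneity,
\begin{equation}\label{taylor}
G(tz+y)-t^2/2=\Psi(y)+O(t^{3\eta})\qquad(y\in\BB).
\end{equation}

\subsection{Fundamental lemmas and their proofs}
In this subsection $H$ is any number with $t^\eta\le H\le\ell$. We say that $z\in\Sigma$ is {\it $H$-generic} if the following two conditions hold for all blocks $J,J'$ and every power of two $U\ge H^{1/2}$.
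\begin{itemize}
\item[(G1)] We have $|\nu_J|\ge1/U$. If $w\in\Z^J$, $|c|\le U^5$ and $|w-c\nu_J|\le U^{-2/5}$, then $w=0$.
\item[(G2)] If $|\beta|\le1$, $u\in\Z^J$, $|u|\le U$ and $U^2\le|c|\le U^{16}$, then $\dist(\beta Q_{J'J}u-c\nu_{J'},\Z^{J'})>U^{-2}$.
\end{itemize}

\begin{Lemma}\label{Lgen}
The points of $\Sigma$ which are not $H$-generic have measure $O(H^{-5})$.
\end{Lemma}
\begin{proof}
Let $C\gg1$, let $\delta>0$ be small, and let $v\in\R^n$ with $|v|/C$ small. We claim that
\begin{equation}\label{meas}
\sigma\big\{z:\ \dist\big((c\nu-Qv)_{J'},\Z^{J'}\big)\le\delta\ \text{ for some }|c|\in[C,2C]\big\}\ll C\delta^{39}.
\end{equation}
By symmetry we may take $c>0$. We have $c\nu-Qv=\Phi(cz)$, where $\Phi(x)=\nabla G(x)-G''(x)v$. The region $\{x\in\Omega_1:C\le F(x)\le3C\}$ is covered by $O(1)$ balls on which $\nabla G$ is uniformly bi-Lipschitz. So is $\Phi$, because its second term has Lipschitz constant $O(|v|/C)$. Also $|\Phi|\ll C$ there. Hence the $x$ in this region with $\Phi(x)_{J'}$ within $O(\delta)$ of $\Z^{J'}$ have volume $O(C^n\delta^{40})$. Each $z$ counted in (\ref{meas}) gives a segment $[c,c+\delta]z$ of such points. Dividing by $C^{n-1}\delta$ proves the claim.

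In (G1), $w\ne0$ forces $|c|\gg1$. We apply (\ref{meas}) with $v=0$ and $\delta=U^{-2/5}$, and sum over dyadic $C\le U^5$. The value $c=1$ also covers the points with $|\nu_J|<1/U$. So (G1) fails on measure $\ll U^{5-78/5}\le U^{-10}$.

In (G2) we round $\beta$ to a multiple of $U^{-3}$, and take $v=\beta u$ and $\delta\asymp U^{-2}$. There are $O(U^{43})$ pairs $(\beta,u)$, so (G2) fails on measure $\ll U^{43+16-78}=U^{-19}$. It remains to sum over $U\ge H^{1/2}$.
\end{proof}

We use the ellipsoids
$$\Gamma_J(U,C)=\{u\in\R^J:\ U^{-2}|u|^2+C^2(\nu_J\cdot u)^2\le1\},\qquad\Gamma_J=\Gamma_J(\ell,t/\ell^2).$$
They satisfy
\begin{equation}\label{polar}
\Gamma_J(U,C)^\circ=\{x/U+cC\nu_J:\ |x|^2+c^2\le1\},\qquad|\Gamma_J|\le\frac{\ell^{41}}{t|\nu_J|}.
\end{equation}
If $z$ is $H$-generic, then by (G1) the ellipsoid $\Gamma_J(U^{1/2},U^4)$ is thick for every power of two $U\ge H^{1/2}$. Taking $U\asymp\ell$ shows that $\Gamma_J$ is thick.

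The ellipsoid $\Gamma_J$ is very flat and in general has no nonzero lattice vector of length $t^{o(1)}$. The next lemma overcomes this by shortening and thickening it alternately.

\begin{Lemma}\label{Lbias}
Let $z$ be $H$-generic and let $J,J'$ be blocks. Let $|\beta|\le4/H$, $B=\beta Q_{J'J}$, $B_0=\pi_{J'}B\pi_J$ and $\lambda=\|B_0\|>0$. If $B_0$ has $s$ singular values $\gg\lambda$, then
$$b(B;\Gamma_J,\Gamma_{J'})\ll\Big(\lambda^{1/3}+\frac1{\lambda\ell^2}\Big)^s.$$
\end{Lemma}
\begin{proof}
Write $[U,C;U',C']=b(B;\Gamma_J(U,C),\Gamma_{J'}(U',C'))$.

{\bf Step 1: Change of scale.} Let $V\ge H^{1/2}$ be a power of two and let $C'\le V^{16}$. Then, for any $C$,
\begin{equation}\label{thicken}
[V,C;V^2,C']\ll[V,C;V^2,V^2].
\end{equation}
Indeed, a pair counted in (\ref{count}) for the left side has $|u|\le V$ and $Bu-w=x+c\nu_{J'}$, with $|x|\le V^{-2}$ and $|c|\le V^{16}$. By (G2), $|c|<V^2$. Thus $Bu-w\in2\Gamma_{J'}(V^2,V^2)^\circ$, and (\ref{cover}) gives (\ref{thicken}). By symmetry, (\ref{thicken}) also holds with the roles of the two ellipsoids exchanged. Using it alternately with Lemma \ref{Lb}(a), first at scale $V^2$ and then at scale $V$, we obtain
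\begin{align*}
[V^4,V^{16};V^4,V^{16}]&\le[V^2,V^{16};V^4,V^{16}]\ll[V^2,V^{16};V^4,V^4]\\
&\le[V^2,V^{16};V,V^4]\ll[V^2,V^2;V,V^4]\le[V,V^4;V,V^4].
\end{align*}

Let $U$ be the largest power of two not exceeding $\min(\ell,\lambda^{-2/3})$. Since $\lambda\ll1/H$, we have $U\ge H^{1/2}$. Choose $j\ge0$ such that $V=U^{4^j}$ satisfies $V\le\ell<V^4$. Then $j$ is bounded in terms of $\eta$. As $t/\ell^2\le\ell$, we have $\Gamma_J(V,V^4)\subset\Gamma_J$, and likewise for $J'$. Applying the chain $j$ times gives
$$b(B;\Gamma_J,\Gamma_{J'})\ll[U,U^4;U,U^4].$$

{\bf Step 2: The last scale.} Let $(u,w)$ be counted in (\ref{count}) for $[U,U^4;U,U^4]$. Since $|\nu_J|,|\nu_{J'}|\ge1/U$, we have $|u-\pi_Ju|\le U^{-3}$ and
$$Bu=B_0u+c'\nu_{J'}+O(U^{-3}),\qquad c'\ll U^2.$$
Moreover $|B_0u|\le\lambda U\le U^{-1/2}$. Hence $w=c\nu_{J'}+O(U^{-1/2})$ with $c\ll U^4$, and (G1) gives $w=0$. Applying $\pi_{J'}$ to $Bu\in\Gamma_{J'}(U,U^4)^\circ$, we get $|B_0u|\ll1/U$.

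Let $\pi$ be the orthogonal projection onto the span of the first $s$ right singular vectors of $B_0$. This span lies in $\nu_J^\perp$. For a suitable constant $K\ge1$, the vector $u$ lies in
$${\cal C}=\{u\in\Gamma_J(U,U^4):\ |\pi u|\le K/(\lambda U)\}.$$
This body contains the thick ellipsoid $\Gamma_J(U^{1/2},U^4)$. So it has $\ll\vol{\cal C}\ll(\lambda U^2)^{-s}|\Gamma_J(U,U^4)|$ lattice points. Since $\lambda U^2\asymp\min(\lambda\ell^2,\lambda^{-1/3})$, the lemma follows.
\end{proof}

Define
$$W_J(\beta)=\sup_{\xi\in\R^J}\ \frac1{|\Gamma_J|}\Big|\sum_{u\in\Z^J}\gamma_{\Gamma_J}(u)\,e\big(\tfrac\beta2Q_{JJ}[u]+\xi\cdot u\big)\Big|.$$

\begin{Lemma}\label{Lmean}
If $z$ is $H$-generic and $J$ is rich, then $W_J\ll1$ and
$$\int_{|\beta|\le2/H}W_J(\beta)^{7/15}\,d\beta\ll\ell^{-2}.$$
\end{Lemma}
\begin{proof}
Put $\gamma=\gamma_{\Gamma_J}$ and $b(\beta)=b(\beta Q_{JJ};\Gamma_J,\Gamma_J)\ll1$. Square the sum defining $W_J$ and use the identity $\gamma(x)\gamma(x+u)=\gamma(u)^{1/2}\gamma(x+u/2)^2$. Applying (\ref{poisson}) to the sum over $x$ gives
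$$W_J(\beta)^2\ll|\Gamma_J|^{-1}\sum_{u,w}\gamma(u)^{1/2}\gamma_{\Gamma_J^\circ}(\beta Q_{JJ}u-w)^{1/2}\ll b(\beta).$$

Let $E_\delta=\{|\beta|\le2/H:b(\beta)\ge\delta\}$, where $0<\delta\ll1$. For distinct $\beta,\beta'\in E_\delta$, Lemma \ref{Lb}(b) and Lemma \ref{Lbias} with $s=35$ give
$$\delta^2\ll\big(|\beta-\beta'|^{1/3}+|\beta-\beta'|^{-1}\ell^{-2}\big)^{35}.$$
So either $|\beta-\beta'|\gg\delta^{6/35}$ or $|\beta-\beta'|\ll\delta^{-2/35}\ell^{-2}$. Therefore $E_\delta$ is covered by $O(\delta^{-6/35})$ intervals of length $O(\delta^{-2/35}\ell^{-2})$. Summing over dyadic $\delta\ll1$,
$$\int_{|\beta|\le2/H}b(\beta)^{7/30}d\beta\ll\ell^{-2}\sum_\delta\delta^{7/30-8/35}=\ell^{-2}\sum_\delta\delta^{1/210}\ll\ell^{-2}.\qedhere$$
\end{proof}

Let $\YY_J$ be the projection of $\YY$ to $\R^J$. A {\it slice} of $\YY_J$ is a nonempty set of the form
$$S=\{x\in\YY_J:\ j\ell^2\le t\,\nu_J\cdot x<(j+1)\ell^2\},\qquad j\in\Z.$$
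There are $O(t/\ell)$ slices. If $x,x_0\in S$, then $x-x_0\in\Z^J$ and $\gamma_{\Gamma_J}(x-x_0)\gg1$.

\begin{Lemma}\label{Lup}
Let $z$ be $H$-generic and let $I$ be an interval of length $H'\ge H$.

(a) If $J$ is rich, $Y\ge1$ and $|\xi|\le Y\ell$, then
$$\#\{x\in\YY_J:\ t\,\nu_J\cdot x+\tfrac12Q_{JJ}[x]+\xi\cdot x\in I\}\ll\frac{YH'\ell^{39}}{t|\nu_J|}.$$

(b) We have $\#\{y\in\YY:\Psi(y)\in I\}\ll H'\ell^{n-1}/t$. In particular $\sum_{y\in\YY}\omega_{H'}(\Psi(y))\ll\ell^{n-1}/t$.
\end{Lemma}
\begin{proof}
By subdivision we may assume $H'=H$. The points counted in (a) then lie in $O(Y)$ slices. Majorize the indicator of a slice by a multiple of $\gamma_{\Gamma_J}(x-x_0)$. By (A) and Lemma \ref{Lmean}, the slice contributes $\ll H|\Gamma_J|\int_{|\beta|\le1/H}W_J\ll H|\Gamma_J|\ell^{-2}$. Now use (\ref{polar}).

For (b), use Lemma \ref{Lrich} to choose a rich block containing an index $i$ with $|\nu_i|\gg1$. Fix the other coordinates and apply (a) with $Y\ll1$.
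\end{proof}

\begin{Lemma}\label{Lbil}
Let $z$ be $H$-generic, let $J,J'$ be disjoint rich blocks, and put $\tau=\|\pi_{J'}Q_{J'J}\pi_J\|$. Let $R\ge1$ and $k(u)=\int\widehat k(\alpha)e(\alpha u)d\alpha$, where $\widehat k\ll1$ is continuous and supported on
$$\{\alpha:\ |\alpha|\le1/H,\ |\alpha|\tau\ell^2\ge R\}.$$
Let $S\subset\YY_J$ and $S'\subset\YY_{J'}$ be slices, and fix the coordinates $y''$ outside $J\cup J'$. Then for all functions $g,g'$ bounded by $1$,
$$\sum_{x\in S}\sum_{x'\in S'}g(x)g'(x')\,k\big(\Psi(x,x',y'')\big)\ll\big(H^{-1/3}+R^{-1}\big)^{1/30}\,\frac{|\Gamma_J||\Gamma_{J'}|}{\ell^2}.$$
\end{Lemma}
\begin{proof}
Put $\delta=H^{-1/3}+R^{-1}$, $\gamma=\gamma_{\Gamma_J}$ and $\gamma'=\gamma_{\Gamma_{J'}}$. Choose $x_0\in S$ and $x_0'\in S'$, and write $\Theta(u,v)=\Psi(x_0+u,x_0'+v,y'')$. Let $E_\alpha$ be the operator on square-summable sequences with matrix
$$E_\alpha(u,v)=\Big(\frac{\gamma(u)\gamma'(v)}{|\Gamma_J||\Gamma_{J'}|}\Big)^{1/2}e(\alpha\Theta(u,v))\qquad(u\in\Z^J,\ v\in\Z^{J'}).$$
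The $(u,u')$ entry of $E_\alpha E_{\alpha'}^*$ is
$$\frac{(\gamma(u)\gamma(u'))^{1/2}}{|\Gamma_J|}\cdot\frac1{|\Gamma_{J'}|}\sum_v\gamma'(v)\,e\big(\alpha\Theta(u,v)-\alpha'\Theta(u',v)\big).$$
The quadratic part of this phase in $v$ is $\frac12(\alpha-\alpha')Q_{J'J'}[v]$, whatever $u,u'$ are. Taking the Hilbert--Schmidt norm gives $\|E_\alpha E_{\alpha'}^*\|\ll W_{J'}(\alpha-\alpha')$. In the same way $\|E_\alpha^*E_{\alpha'}\|\ll W_J(\alpha-\alpha')$.

When $\alpha'=\alpha$, the phase is $v\cdot\alpha Q_{J'J}(u-u')$ plus a constant. Use (\ref{poisson}) and $(\gamma(u)\gamma(u'))^{1/2}\le\gamma(u-u')^{1/4}$ to bound the absolute row sums. Schur's test and Lemma \ref{Lbias} with $s=1$ then give, on the support of $\widehat k$,
$$\|E_\alpha\|^2\ll b(\alpha Q_{J'J};\Gamma_J,\Gamma_{J'})\ll\delta.$$
For $\alpha,\alpha'$ in this support we combine the two bounds:
$$\|E_\alpha E_{\alpha'}^*\|^{1/2}\ll\delta^{1/30}W_{J'}(\alpha-\alpha')^{7/15},$$
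and similarly for $E_\alpha^*E_{\alpha'}$. By (C) and Lemma \ref{Lmean}, $\|\int\widehat k(\alpha)E_\alpha d\alpha\|\ll\delta^{1/30}\ell^{-2}$.

The sum in the lemma is $(|\Gamma_J||\Gamma_{J'}|)^{1/2}$ times the bilinear form of this operator at the vectors $(g1_S)(x_0+u)\gamma(u)^{-1/2}$ and $(g'1_{S'})(x_0'+v)\gamma'(v)^{-1/2}$. Their squared norms are $O(|\Gamma_J|)$ and $O(|\Gamma_{J'}|)$.
\end{proof}

\subsection{Proof of Theorems \ref{T1} and \ref{T2}}
We treat both theorems together. In Theorem \ref{T2} we put $\mm(f_i)=0$ for all $i$. Since $A$ is arbitrary, we may divide each $f_i$, together with $f_i^\sharp$ and $\mm(f_i)$, by a power of $\log t$. So we assume $|\mm(f_i)|\le1$ and $|f_i(m)|\le1$ for $m\le t^2$. Let
$$H\asymp t^{4\eta},\qquad\LL=(\log t)^A,\qquad Z=\lceil\LL^{100}\rceil,\qquad\delta=(\log t)^{-A'},$$
where $A'$ is large in terms of $A$ and $n$. Fix a Schwartz function $\phi$ such that $\widehat\phi$ is supported in $[-1,1]$ and equals $1$ on $[-\frac12,\frac12]$. Put $\phi_H(u)=H^{-1}\phi(u/H)$. Finally let
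$$v(z)=|\nu|^{-1}\vol_{n-1}\big([-1,1]^n\cap\nu^\perp\big).$$
This function is Lipschitz on $\Sigma$, and $v\asymp1$.

\medskip\noindent{\bf The exceptional set.} Let $E$ be the set of $z\in\Sigma$ with at least one of the following properties:
\begin{enumerate}
\item $z$ is not $H$-generic;
\item $\dist(z,\partial\Omega)<1/\LL$, or $\min_i|\nu_i|<1/\LL$;
\item $z\in\Omega$ does not have property 2, and for some $i$ the number $x=tz_i-\ell$ is exceptional in Definition \ref{Dreg}(iii) for $f_i$, with $L=2\ell$ and exponent $A'$.
\end{enumerate}
In property 3, $X$ is the power of two with $X\le x<2X$. Note that $t/\LL\ll X\ll t$. In Theorem \ref{T2} only $i=1$ is considered.

We claim that $\sigma(E)\ll1/\LL$. For property 1 this follows from Lemma \ref{Lgen}. For property 2 it holds because $\Omega$ is convex and $\nabla G$ is locally bi-Lipschitz. For property 3, take $j\ne i$. The set $\{z:|\nu_j|\ge1/\LL\}$ is covered by $O(\LL^{n-1})$ balls in which $\Sigma$ is a graph over the coordinates other than $z_j$, with $d\sigma\ll\LL\prod_{k\ne j}dz_k$. So property 3 holds on measure $\ll\LL^n\delta$, and the claim follows.

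\begin{Lemma}\label{Lloc}
For $z\in(\Sigma\cap\Omega)\setminus E$,
$$\sum_{y\in\YY}f(tz+y)\,\phi_H(\Psi(y))=\big(\mm\,v(z)+O(1/\LL)\big)\frac{\ell^{n-1}}t.$$
\end{Lemma}
\begin{proof}
Call a quantity {\it negligible} if it is $O(\ell^{n-1}/(t\LL))$.

{\bf Step 1: Distance from a separated equation.} Put $q_{ij}=Q_{ij}/(\nu_i\nu_j)\ll\LL^2$ and
$$\kappa=\max_{i,j,k,l\ \rm distinct}|q_{ik}-q_{il}-q_{jk}+q_{jl}|\ll\LL^2.$$
For distinct $i,j,k$, the number $\frac12(q_{ij}+q_{ik}-q_{jk})$ changes by at most $\kappa/2$ when $j$ or $k$ is changed. Let $\rho_i$ be one of its values. Then $q_{ij}=\rho_i+\rho_j+O(\kappa)$ for $i\ne j$. Put $a_i=\rho_i\nu_i$ and $d_i=Q_{ii}-2a_i\nu_i$; both are $O(\LL^2)$. We obtain
\begin{equation}\label{normal}
\Psi(y)=\sum_i\psi_i(y_i)+(\nu\cdot y)(a\cdot y)+{\cal E}(y),\qquad\psi_i(u)=t\nu_iu+\tfrac12d_iu^2,
\end{equation}
where ${\cal E}$ is a quadratic form with coefficients $O(\kappa)$. Set
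$$H_0=\max(H,\ \kappa\ell^2/Z)\le\ell^2.$$

{\bf Step 2: Replacing $H$ by $H_0$.} We show that $\sum_yf(tz+y)(\phi_H-\phi_{H_0})(\Psi(y))$ is negligible. We may assume $H_0=\kappa\ell^2/Z>H$. Let $i,j,k,l$ attain the maximum $\kappa$, and take disjoint rich blocks $J\supset\{i,j\}$ and $J'\supset\{k,l\}$. In terms of the standard basis, let $\theta={\bf e}_i/\nu_i-{\bf e}_j/\nu_j$ and $\theta'={\bf e}_k/\nu_k-{\bf e}_l/\nu_l$. These vectors are orthogonal to $\nu$, and $|\theta'\cdot Q\theta|=\kappa$. In the notation of Lemma \ref{Lbil}, this gives $\tau\ge\kappa/(2\LL^2)$. The Fourier transform of $\phi_H-\phi_{H_0}$ is supported on $1/(2H_0)\le|\alpha|\le1/H$. So that lemma applies with $R=Z/(4\LL^2)$.

For fixed $y''$, only $O(t/\ell)$ products $S\times S'$ of slices contain a point with $|\Psi|\le\ell^2$, since $S$ determines $S'$ up to $O(1)$ choices. By Lemma \ref{Lbil} and (\ref{polar}), their total contribution is
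$$\ll\ell^{n-80}\cdot\frac t\ell\cdot\Big(\frac{\LL^2}Z\Big)^{1/30}\Big(\frac{\LL\ell^{41}}t\Big)^2\ell^{-2}\le\LL^{2-98/30}\,\frac{\ell^{n-1}}t.$$
On the other products $|\Psi|>\ell^2$. By Lemma \ref{Lup}(b) they contribute $\ll(H_0/\ell^2)\ell^{n-1}/t$, and $H_0/\ell^2\ll\LL^2/Z$. Both amounts are negligible.

On the other hand, the image under $\Psi$ of Lebesgue measure on $\BB$ has density $\ell^{n-1}t^{-1}\big(v(z)+O((|u|+\ell^2)/(t\ell))\big)$ at $u$. Thus $\int_\BB\phi_{H_0}(\Psi)=(v(z)+O(\ell/t))\ell^{n-1}/t$. It remains to prove that
\begin{equation}\label{goal}
\sum_{y\in\YY}f(tz+y)\phi_{H_0}(\Psi(y))-\mm\int_\BB\phi_{H_0}(\Psi(y))\,dy
\end{equation}
is negligible.

{\bf Step 3: Separation of variables.} Cut $\BB$ into $Z^{2n}$ equal cubes $I_1\times\dots\times I_n$. On each of them, ${\cal E}(y)={\cal E}_0+O(H_0/Z)$ for a constant ${\cal E}_0$. Also $t\,\nu\cdot y=\Psi(y)+O(\ell^2)$ and $\ell^3/t=t^{3\eta}$, so
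$$(\nu\cdot y)(a\cdot y)\ll\LL^2\ell\,(|\Psi(y)|+\ell^2)/t\ll(|\Psi(y)|+H_0)/Z.$$
By (\ref{normal}) and the mean value theorem,
$$\phi_{H_0}(\Psi(y))=\phi_{H_0}\Big({\cal E}_0+\sum_i\psi_i(y_i)\Big)+O\big(Z^{-1}\omega_{H_0}(\Psi(y))\big).$$
The error term is negligible in the sum in (\ref{goal}) by Lemma \ref{Lup}(b). It is negligible in the integral too, since the density above is $O(\ell^{n-1}/t)$. Define
$$S_i(\alpha)=\frac1\ell\sum_{m-tz_i\in I_i}f_i(m)e(\alpha\psi_i(m-tz_i)),\qquad T_i(\alpha)=\frac{\mm(f_i)}\ell\int_{I_i}e(\alpha\psi_i(u))\,du.$$
These are bounded by $1$. Put ${\cal S}=\prod S_i$ and ${\cal T}=\prod T_i$. By Fourier inversion, each small cube contributes $\ll\ell^n\int_{|\alpha|\le1/H_0}|{\cal S}-{\cal T}|$. As $A'$ is large, it is enough to show that
\begin{equation}\label{goal2}
\int_{|\alpha|\le1/H_0}|{\cal S}-{\cal T}|\,d\alpha\ll\frac{\delta^{1/3}Z^2}{t\ell}.
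\end{equation}

{\bf Step 4: A mean value.} Let $J$ be rich and put $\psi_J(x)=\sum_{i\in J}\psi_i(x_i)$. Fix $x'\in\YY_J$ and let $u=\psi_J(x')\ll t\ell$. If $x\in\YY_J$ and $|\psi_J(x)-u|\le H_0$, then $\nu_J\cdot x=u/t+O(\LL^2\ell^2/t)$. Applying (\ref{normal}) to the vector $x$ extended by zero, we get
$$t\,\nu_J\cdot x+\tfrac12Q_{JJ}[x]-\frac ut\,a_J\cdot x=u+O\big(H_0+\LL^4t^{3\eta}+\kappa\ell^2\big)=u+O(ZH_0).$$
By Lemma \ref{Lup}(a) with $Y\ll\LL^2$, there are $\ll\LL^3ZH_0\ell^{39}/t$ such $x$. Now (A) gives
$$\int_{|\alpha|\le1/H_0}\prod_{i\in J}|S_i|^2\,d\alpha\ll\frac{Z^2}{t\ell}.$$
We apply H\"older's inequality with three disjoint rich blocks to bound $\int|{\cal S}|^{2/3}$. For ${\cal T}$ we note that $\psi_i'$ is monotone with $|\psi_i'|\gg t/\LL$, so $T_i\ll\LL/(|\alpha|t\ell)$. Together these give
$$\int_{|\alpha|\le1/H_0}\big(|{\cal S}|^{2/3}+|{\cal T}|^{2/3}\big)d\alpha\ll\frac{Z^2}{t\ell}.$$
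So (\ref{goal2}) follows if ${\cal S}(\alpha)-{\cal T}(\alpha)\ll\delta$ for all $|\alpha|\le1/H$.

{\bf Step 5: The pointwise bound.} In Theorem \ref{T2} we have $S_1\ll\delta$ by (\ref{unif}) and ${\cal T}=0$, so we are done. In Theorem \ref{T1}, (\ref{unif}) gives $S_i=S_i^\sharp+O(\delta)$, where $S_i^\sharp$ is the same sum with $f_i^\sharp$ in place of $f_i$.

Suppose first that $|\alpha|t\le\ell^{-1/2}$. Then $\alpha\psi_i'\ll\ell^{-1/2}$. The sum of $e(\alpha\psi_i)$ over a residue class modulo $r$ is therefore $r^{-1}\int_{I_i}e(\alpha\psi_i)+O(\ell^{1/2})$. By Definition \ref{Dreg}(i),(ii), $S_i^\sharp=T_i+O(\delta)$ for all $i$, which suffices.

Suppose now that $|\alpha|t>\ell^{-1/2}$. Then ${\cal T}\ll\delta$, and it is enough to find one $i$ with $|S_i^\sharp|\le\delta$. Assume there is none. Then for each $i$ there is a residue class, to a modulus $t^{o(1)}$, on which the sum of $e(\alpha\psi_i)$ has absolute value at least $\ell t^{-o(1)}$. Apply (B) to each of these sums and take a common multiple. We obtain a positive integer $q=t^{o(1)}$ and points $u_i\ll\ell$ with
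$$\|q\alpha d_i\|\le t^{o(1)}\ell^{-2},\qquad\|q\alpha(t\nu_i+d_iu_i)\|\le t^{o(1)}\ell^{-1}\qquad(1\le i\le n).$$
Since $|\alpha|\le1/H$, we have $|q\alpha d_i|<1/2$. So the first inequality bounds $|q\alpha d_i|$ itself, and the second gives $\|q\alpha t\nu_i\|\le t^{o(1)}/\ell$ for all $i$. Apply (G1) with any block, $U\asymp\ell$ and $c=q\alpha t$. It shows that the nearest integers are $0$. As $|\nu_i|\ge1/\LL$, we get $|\alpha|t\le t^{o(1)}/\ell$, a contradiction.
\end{proof}

\noindent{\bf The contribution of exceptional cubes.} Put $\NN(z)=t\ell^{1-n}\sum_{y\in\YY}\omega_H(\Psi(y))$. For every measurable $E'\subset\Sigma$,
\begin{equation}\label{exc}
\int_{E'}\NN(z)\,d\sigma(z)\ll\sigma(E')+H^{-2}.
\end{equation}
Indeed, $\NN\ll1$ at $H$-generic points by Lemma \ref{Lup}(b). Let $H'=2^jH\le\ell$ with $j\ge1$. The points which are $H'$-generic but not $H'/2$-generic have measure $O(H'^{-5})$ by Lemma \ref{Lgen}. At these points $\NN\ll H'$, because $\omega_H\le H'\omega_{H'}$. The remaining points have measure $O(\ell^{-5})$. There we use the trivial bound $\NN\ll t\le\ell^3$, which follows by summing first over a coordinate with $|\nu_i|\gg1$. This proves (\ref{exc}).

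\medskip\noindent{\bf Summation over the cubes.} Let $m\in\Omega$ satisfy $|F(m)-t|\le1$, and put $z_0=m/F(m)$. Inside $\BB$, the hypersurface $m-t\Sigma$ is a graph over $\nu(z_0)^\perp$ of height $O(1)$ and slope $O(\ell/t)$. Hence
\begin{equation}\label{partition}
\int_\Sigma1_\BB(m-tz)\,\frac{d\sigma(z)}{v(z)}=\Big(\frac\ell t\Big)^{n-1}\big(1+O(1/\ell)\big).
\end{equation}
From (\ref{taylor}), (\ref{exc}) and (\ref{partition}) we first obtain
\begin{equation}\label{upper}
\sum_{m\in\Z^n\cap\Omega,\ |F(m)-t|\le1}\omega_H\big(G(m)-t^2/2\big)\ll t^{n-2}.
\end{equation}

Next consider $\sum_{m\in\N^n\cap\Omega}f(m)\phi_H(G(m)-t^2/2)$. By the rapid decay of $\phi$, the terms with $|F(m)-t|>1$ contribute $O(1)$, with or without the weight (\ref{partition}) normalized by $(t/\ell)^{n-1}$. Insert this weight and exchange sum and integral. By (\ref{taylor}) we may replace the kernel by $\phi_H(\Psi)$, with error $O(t^{-\eta}\omega_H(\Psi))$. By (\ref{exc}), these errors and the set $E$ contribute $O(t^{n-2}/\LL)$. For $z\notin E$, the cube $tz+\BB$ lies inside $\Omega$ or outside $\Omega$ according as $z$ does. So Lemma \ref{Lloc} gives
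\begin{equation}\label{smooth}
\sum_{m\in\N^n\cap\Omega}f(m)\,\phi_H\big(G(m)-t^2/2\big)=\mm\,n\VV\,t^{n-2}+O(t^{n-2}/\LL).
\end{equation}

\medskip\noindent{\bf Removal of the smoothing.} Take $\eta=\min(\eps/5,1/100)$ and $H=t^{4\eta}$. Apply (\ref{smooth}) with this same $H$ at each $\rho\in[t,t+h]$ in place of $t$, and integrate against $\rho\,d\rho$. The right side becomes
$$\mm\,\VV\,\big((t+h)^n-t^n\big)+O(ht^{n-1}/\LL).$$
On the left, for any fixed $K$, the weight of $f(m)$ is
$$1_{t<F(m)\le t+h}+O_K\Big(\sum_{\rho\in\{t,\,t+h\}}\big(1+|G(m)-\rho^2/2|/H\big)^{-K}\Big).$$
By (\ref{upper}), and by taking $K$ large for the distant terms, the error contributes $O(Ht^{n-2})$. This is $O(ht^{n-1-\eta})$, since $ht\ge t^{5\eta}$. Theorems \ref{T1} and \ref{T2} are proved.\qed

\subsection{Verification of the examples}
For a periodic function take $g^\sharp=g$. For $\mu$ use (D). In the other cases let $D=\exp(\sqrt{\log X})$. By Markov's inequality, the conclusion of (D) holds for any function $g$ with $\sum_{m\le3X}|g(m)|\ll X\log^{-A}X$ for every $A$. Call such a function small.

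For the $k$-free integers take $g^\sharp(m)=\sum_{d^k\mid m,\ d^k\le D}\mu(d)$. Its mean is $1/\zeta(k)+O(D^{-1/2})$. Also $\sum_{m\le3X}|g-g^\sharp|\ll XD^{-1/2}$, so $g-g^\sharp$ is small.

For $\Lambda$, the fundamental lemma of the sieve \cite[Lemma 6.3]{IK} gives weights $|\lambda_d|\le1$, supported on $d\le D$, with
$$\sum_{d\mid m}\lambda_d\ge1_{(m,\Pi)=1},\qquad\sum_d\frac{\lambda_d}d=\frac{\varphi(\Pi)}\Pi\Big(1+O\big(e^{-(\log X)^{2/5}}\big)\Big).$$
Take $g^\sharp(m)=\frac\Pi{\varphi(\Pi)}\sum_{d\mid m}\lambda_d$. The same lemma gives a minorant whose mean satisfies the same estimate, so $g^\sharp-\Lambda_X$ is small. Now (D) shows that $\Lambda$ is regular. So is $\vartheta$, because $\Lambda-\vartheta$ is small.\qed

\subsection{Proofs of the corollaries}
{\bf Corollary \ref{C1}.} The $k$-free case is contained in Theorem \ref{T1}. For the primes, apply Theorem \ref{T1} with all $f_i=\vartheta$, and let $\LL=(\log t)^{n+1}$. If $m$ lies in the shell and has a coordinate below $t/\LL$, then $m/F(m)$ is within $O(1/\LL)$ of $\partial\Omega$. Cover the range of $G(m)$ by $O(ht/H)$ intervals of length $H$. For each of them use (\ref{partition}) and (\ref{exc}), with $E'$ an $O(1/\LL)$-neighbourhood of $\partial\Omega$. This shows that there are $O(ht^{n-1}/\LL)$ such lattice points. Every other prime point has weight $(1+o(1))(\log t)^n$.\qed

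\smallskip\noindent
{\bf Corollary \ref{C2}.} Choose a narrow closed convex cone $\Omega\subset\R_+^n$ with nonempty interior, on which $P>0$ and $\det P''\ne0$ away from $0$. Put $F=P^{1/d}$. Euler's identities give
$$\det G''=\frac1{d-1}\Big(\frac{P^{2/d-1}}d\Big)^n\det P'',$$
so $F$ is curved on $\Omega$. We may assume $\eps<1$. Apply Corollary \ref{C1} with $t=N^{1/d}$ and $h=t^{-1+\eps}$, and note that $(t+h)^d-t^d\ll N^{1-2/d+\eps/d}$.\qed

\smallskip\noindent
{\bf Corollary \ref{C3}.} For a large integer $N$, define $t$ and $h$ by $t^c=N$ and $(t+h)^c=N+\frac12$. Then $h\asymp t^{1-c}$, and Corollary \ref{C1} applies with any positive $\eps<2-c$.\qed

\end{document}
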